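\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bw}{\mathbf w}

\begin{document}

\title[Blow-up for defocusing waves]{Finite time blow-up for the defocusing energy supercritical wave equation on $\R^{3+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $p\ge7$ we construct real, smooth, compactly supported data for which the solution of
$$u_{tt}-\Delta u+u^p=0$$
on $\R^{3+1}$ blows up in finite time. This covers all energy supercritical odd powers in three dimensions, and in particular the septic equation. The solution is an infinite cascade of interacting wave packets. Each generation raises its own frequency and then amplifies exponentially small waves, already present in the data, which become the next generation.
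\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued solutions of the defocusing wave equation on $\R^{3+1}$,
\begin{equation}\label{NLW}
\Box u+u^p=u_{tt}-\Delta u+u^p=0,\qquad p\ \text{odd}.
\end{equation}
For $p\ge7$ the conserved energy is positive but supercritical. Krieger and Schlag \cite{KS} took $p=7$ as the model case and found a class of large smooth solutions which exist for all positive times. Behind their work lies the question, listed as a problem by Bourgain \cite{Bo}, whether \emph{all} smooth solutions are global. We show that they are not.

\begin{thm}\label{thm:1}
Let $p\ge7$ be odd. There are real data $(u_0,u_1)\in C_c^\infty(\R^3)\times C_c^\infty(\R^3)$ for which the maximal smooth solution of \eqref{NLW} has a finite lifespan $T_*$, and $\limsup_{t\to T_*}\|u(t)\|_{L^\infty}=\infty$.
\end{thm}

Together with \cite{Jo,St,Gr}, this shows that an odd power gives global regularity on $\R^{3+1}$ if and only if $p\le5$. By scaling, the energy of the data can be arbitrarily small. By adding dummy variables and using finite propagation speed, the theorem extends to $\R^{d+1}$ for all $d\ge3$. It follows from a local statement.

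\begin{thm}\label{thm:2}
Let $p\ge7$ be odd. For some $t_0<0$ there is a real solution of \eqref{NLW}, smooth on $\{t_0\le t<0,\ |\mathbf x|\le|t|\}$ up to the boundary, such that
\[
\limsup_{t\to0}\ |t|^{\frac{2.1}{p-1}}\sup_{|\mathbf x|\le|t|}|u(t,\mathbf x)|=\infty .
\]
\end{thm}

The growth is thus faster than the self-similar rate $|t|^{-2/(p-1)}$. The solutions are not radial, and we make no claim about the radial problem or about stability.

A nonlinear wave of size $L$ needs energy $L^{(p-5)/(p-1)}$. For $p>5$, a process which passes a fixed fraction of the energy from scale $L$ to scale $L/K$, with $K$ large, can therefore repeat itself. We build such a process out of modulated plane waves of two kinds. \emph{Carriers} transport the energy, and they propagate almost linearly. \emph{Control waves} are very many weak waves which focus on thin slabs. A carrier crossing a slab feels a large mass and a large cubic nonlinearity, both of which we can prescribe.

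In one kind of slab, many carriers merge into one, whose frequency is then tripled repeatedly. In the other kind, two carriers collide and amplify \emph{seeds} of size $e^{-cn^2}$, where $n$ numbers the generation. The amplified waves converge on a smaller region and form the later carriers and control waves. The seeds come from the initial data, and their size makes the data smooth.

Section~\ref{sec:ode} solves the ordinary differential equations which govern the slabs. Section~\ref{sec:geo} fixes the rays and frequencies. Its main point is to find very large sets of null vectors which create no new null directions and have tolerable small divisors. Sections~\ref{sec:prof} and~\ref{sec:ind} construct an approximate solution. In Section~\ref{sec:exact} we remove the error by solving backward from the singular point. The defocusing sign is used there, since it gives the low frequencies a positive mass.

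We close with some earlier work. Kenig and Merle \cite{KM} and Killip and Visan \cite{KV} showed that a singularity of \eqref{NLW} forces the critical norm to be unbounded. Tao \cite{Ta} obtained blow-up in three dimensions for defocusing systems with a specially designed potential. After Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} had treated the Schr\"odinger equation, complex-valued blow-up solutions of the wave equation were found for $d\ge4$ in \cite{SWZ1,BC}. The closest results concern real solutions. Cadiot, Ionescu and Palasek \cite{CIP} prove blow-up, with computer assistance, for $p=3,5,7$ in dimensions $d\ge9,7,6$ respectively. Shao, Wei and Zhang \cite{SWZ2} do so for $d\ge4$ and all large odd $p$, and they observe that the imploding fluid profiles on which they rely do not exist for $d=3$.

Several of our ideas come from elsewhere. Blow-up by a self-replicating circuit is Tao's \cite{TaNS}. Layers which amplify smaller layers were used by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and then for the unforced Euler equations \cite{OA,ABC}. Energy transfer through designed resonances goes back to \cite{CKSTT}. The expansions are those of nonlinear geometric optics \cite{JMR}. Selecting a resonance by modulating the medium is the quasi-phase matching of \cite{ABDP}, and the bundles in Section~\ref{sec:shapes} use the root-flipping ambiguity of phase retrieval.

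\section{Two model problems}\label{sec:ode}

Throughout, ``Gevrey'' means Gevrey of order two, and all cutoffs are Gevrey.

\subsection{Raising the frequency}
In this section a \emph{beam} is a symbol $k$. It carries \emph{modes} $\xi=mk$, $m$ odd, with amplitudes $a_\xi=\overline{a_{-\xi}}$. A \emph{cluster} consists of a main beam $k_*$ and $J_0$ triples $(k_1,k_2,k_3)$, subject only to the relations
\begin{equation}\label{rel}
3k_1+3k_2=k_*+5k_3 .
\end{equation}
Put $\ka_{mk}=m$ and consider
\begin{equation}\label{ode}
\ka_\xi\dot a_\xi=\frac i3\,G\sum_{\xi_1+\xi_2+\xi_3=\xi}e^{i\la\tau\Delta}a_{\xi_1}a_{\xi_2}a_{\xi_3},
\qquad \Delta=\sum_{j=1}^3\frac1{\ka_{\xi_j}}-\frac1{\ka_\xi}.
\end{equation}
The \emph{trivial} terms, in which some $\xi_j=\xi$, add up to $iG(2I-|a_\xi|^2)a_\xi$, where $I=\sum_{\ka_\xi>0}|a_\xi|^2$. The others are \emph{merging} terms, which come from $m$ times \eqref{rel} and have $|\Delta|=8/(15|m|)$, and \emph{collinear} terms, which involve one beam only. For the latter, with $\xi=mk$ and $\xi_j=m_jk$,
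\begin{equation}\label{gap}
|\Delta|=\frac1{|m|}\prod_{j=1}^3\frac{|m-m_j|}{|m_j|}\ge\frac1{8m^4}.
\end{equation}
We take $G=1+2\operatorname{Re}\sum_jg_j(\tau)e^{i\la\tau\Delta_j}$, a finite sum with rational $\Delta_j\ne0$. The \emph{averaged system} is obtained by deleting all terms which oscillate in $\la\tau$. It conserves the energy $\sum_{\ka_\xi>0}\ka_\xi^2|a_\xi|^2$.

\begin{lem}\label{lem:conv}
Let $K_1$ be a power of $3$ and $0<\theta<1/4$. For all large $J_0$ there are $T,\sigma>0$, numbers $\Delta_j$, Gevrey functions $|g_j|\le1/4$ with disjoint compact supports in $(0,T)$, and data $a^0$ on the modes $m=\pm1$, with the following properties. We have $0<|a^0_{k_*}|\le\theta$ and $|a^0_k|\le J_0^{-1/2}$ for $k\ne k_*$. For $0\le\chi\le1$, the solution of the averaged system with data $\chi a^0$ has $\sum e^{2\sigma|m|}|a_{mk}|\le C$, and its value $a^1(\chi)$ at time $T$ satisfies
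\begin{equation}\label{top}
|a^1_{K_1k_*}(1)|^2\ge\frac1{10K_1^2},\qquad |a^1_{mK_1k_*}(\chi)|^2\le m\,|a^1_{K_1k_*}(1)|^2\quad(m\ge1).
\end{equation}
\end{lem}

\begin{proof}
Start from $a_{k_*}=\theta$, $a_{k_1}=a_{k_2}=J_0^{-1/2}$, $a_{k_3}=0$. All triples evolve alike. The trivial terms rotate each amplitude at a real rate, and we use variables in which this rotation is removed. In each step we select one relation, let $\Delta_j$ be its value of $|\Delta|$, and let the phase of $g_j$ follow the solution. The selected term then has a constant coefficient with any phase we like.

First consider tripling. Suppose that $|m_1|,|m_2|,|m_3|$ are powers of $3$ and $\Delta\in\Z[1/3]$. Then $|m_1+m_2+m_3|$ is a power of $3$ as well. Four signed powers of $3$ add up to zero only if they cancel in pairs or three of them coincide. Hence, if only powers of $3$ are populated and $\Delta_j=8/(3m)$ with $m$ a power of $3$, only the modes $mk$ and $3mk$ interact. Starting from $a_{3mk}=0$, their moduli satisfy $m\dot x=-|g|x^2y$, $9m\dot y=|g|x^3$. So any fraction less than one of the energy can be moved up.

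We apply this with $m=1$ and $|g|=J_0^{-2}$ to move up half the energy of $k_1$ and $k_2$. This takes time $O(J_0^3)$. In the main beam the same term oscillates with frequency $3\theta^2+o(1)$, and one integration by parts gives $a_{3k_*}=O(J_0^{-2})$.

Next take $\Delta_j=8/15$ and $|g|=1/4$. A collinear relation with two indices $\pm1$ has $|\Delta|>2$. The equations for the higher modes of $k_*$ are therefore quadratic in those modes, which stay $O(J_0^{-2})$ for times $O(J_0^{1/2})$. In the time variable $\tau/(2J_0^{1/2})$, the quantities $w=|a_{k_*}|$, $x=J_0^{1/2}|a_{3k_1}|$, $y=J_0^{1/2}|a_{5k_3}|$ follow
\[
w'=x^2y,\qquad 5y'=x^2w,\qquad 3x'=-xyw
\]
up to $O(J_0^{-1/2})$. Here $w^2+3x^2=\theta^2+1/6$ and $x\to0$. We stop when $w^2>1/8$. Then we triple the main beam $\log_3K_1$ times, losing less than a fifth of its energy. This takes a time independent of $J_0$, and gives the first inequality in \eqref{top} strictly. It persists when the $g_j$ are approximated by Gevrey functions.

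Now multiply the data by the $\chi\in(0,1]$ which maximizes $|a^1_{K_1k_*}(\chi)|$. This gives the second inequality for $m=1$. For $m\ge3$ it follows from energy conservation, as $(2+\theta^2)/27<1/10$. Finally, the energy bounds $\sum|a_\xi|$, so $Y=\sum(e^{2\sigma|m|}-1)|a_{mk}|$ obeys $\dot Y\le CY(1+Y)^2$ with $Y(0)=O(\sigma)$. We take $\sigma$ small.
\end{proof}

We also need two versions with the main beam alone and $0<|a^0_{k_*}|\le\theta$. In the \emph{idle} version $G=1$. In the \emph{tripling} version we perform one tripling step and normalize the data so that $|a^1_{3k_*}(\chi)|$ is maximal at $\chi=1$.

\subsection{Amplification}
Consider pairs of modes $(\xi,\tilde\xi)$ with positive $\ka$'s: one \emph{pump} pair $(\xi_+,\xi_-)$, and finitely many pairs $(k,\tilde k)$ of a \emph{signal} and its \emph{idler}. Put $Z=\sum_{\rm pairs}a_\xi a_{\tilde\xi}$ and
\begin{equation}\label{amp}
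\ka_\xi\dot a_\xi=i\big(2(I-I^0)-|a_\xi|^2+b_\xi^2\big)a_\xi+2i\,\overline{a_{\tilde\xi}}\,(Z-a_\xi a_{\tilde\xi}).
\end{equation}
There may be further, unpaired modes. They only rotate and contribute a constant to $I$. The constants $b_\pm=b_{\xi_\pm}>0$ and $I^0$ are reference values, and $b_k=b_{\tilde k}=0$. Small signals grow at the rate $\gamma_k=2b_+b_-(\ka_k\ka_{\tilde k})^{-1/2}$.

\begin{lem}\label{lem:amp}
Let $b_+=b_-$. There is $\epsilon_0>0$, depending only on a bound for the ratios of the $\ka$'s of the paired modes, such that the following holds for large $T$. Prescribe the pump and unpaired modes at $\tau=0$, with $|a_{\xi_\pm}|$ and their contribution to $I$ within $T^{-3}$ of $b_\pm$ and $I^0$. Let $\sum|y_k|^2\le\epsilon_0b_+^2$. Then \eqref{amp} has a solution with
\[
a_{\tilde k}(0)=0,\qquad a_k(T)=y_k,\qquad |a_k|+|a_{\tilde k}|\le C|y_k|e^{\gamma_k(\tau-T)} .
\]
In these weighted norms it is analytic in the data and their conjugates, with radius $T^{-C}$.
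\end{lem}

\begin{proof}
Rescale so that $b_\pm=1$ and $\ka\simeq1$. Suppose that signals and idlers obeying the bound are given, and solve for the pumps. Their moduli stay within $CT^{-3}+C\epsilon_0e^{c(\tau-T)}$ of $1$. Hence their phases move by at most $e(\tau)=CT^{-2}+C\epsilon_0e^{c(\tau-T)}$. With these coefficients, $(a_k,\overline{a_{\tilde k}})$ solves a linear system within $O(e)$ of a constant off-diagonal one with eigenvalues $\pm\gamma_k$. The Green function of the latter, for our boundary conditions, is $O(e^{-\gamma_k|\tau-\tau'|})$. Since $\int_0^Te$ is small, we recover the bound. For differences the same estimates gain a factor $C\epsilon_0$ in the $\ell^2$ sum of the weighted suprema. So we have a contraction, which is analytic in the data.
\end{proof}

\section{Rays and frequencies}\label{sec:geo}

Write $p=2s+1$, so that $s\ge3$. Let $K_1$ be a large power of $3$ and $K=K_1^{8/9}$. A constant is \emph{absolute} if it does not depend on $K$. After $K$ we fix $\theta=K^{-3}$ and $J_0$. No constant depends on the generation $n$, which is large. Put
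\begin{gather*}
\ell=\log n,\qquad \la=e^{\ell^2},\qquad \delta=\la^{-0.001},\qquad P=\lceil e^{\sqrt n}\rceil,\\
D_n=K^{-n},\qquad L_n=\la^{-1.8}D_n .
\end{gather*}
The packets of generation $n$ have size $L_n$ and travel distances of order $D_n$. The letter $\La$ denotes any quantity $\exp(\ell^C)$. Over $\ell^3$ generations $\la$ and $P$ change by factors $1+o(1)$, which we ignore.

Points are $x=(t,\mathbf x)$, $x\cdot y$ is the Minkowski product, $q^2=q\cdot q$, and $|x|$ is Euclidean. \emph{Stage $n$} is the interval $-D_{n-1}/2\le t\le-D_n/2$. Let $\cC=\{|\mathbf x|\le-t\}$ and $\cC^+=\{t<0,\ |\mathbf x|\le-t+L(t)\}$, where $L(t)$ is smooth, decreasing and comparable to $L_n$ in stage $n$. Both sets contain the causal past of each of their points.

Genericity will come from the inequality of Brudnyi and Ganzburg \cite{BG}: if $F$ is a polynomial of degree $d$, $B\subset\R^j$ is a convex body and $E\subset B$ is measurable, then
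\begin{equation}\label{remez}
\sup_B|F|\le(4j|B|/|E|)^d\sup_E|F| .
\end{equation}
We apply it to angles and rotations through rational parametrizations.

\subsection{The network of rays}
Let $\bar e_n$ be the coordinate vector with index $n$ mod $3$. We choose unit vectors $e_n,f_n\perp e_{n-1}$, close to $\bar e_n$ and $(\bar e_n+\bar e_{n+1})/\sqrt2$. The \emph{gates} of generation $n$ are
\[
X_n^\pm=D_n(-1,\pm\beta e_n),\qquad Y_n=\tfrac{K^2}{K^2+1}D_n(-1,f_n),\qquad \beta=\tfrac{K-1}{\sqrt{K^2+1}} .
\]
Each is null separated from both $X_{n-1}^\pm$. At $X=X_n^\pm$ let $Q$ have the direction $(X-X_{n-1}^+)+(X-X_{n-1}^-)$. At $X=Y_n$ let it have the direction $(X-X_{n-1}^+)+3(X-X_{n-1}^-)$. The \emph{edges} of generation $n$ are:
\begin{itemize}
\item the carrier edges from $X_n^\pm$ through the next three gates, continued until they leave $\cC$;
\item the control edge from $Y_n$ to $0$;
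\item for each of these, the idler edge, which leaves the same gate in the other null direction of the plane spanned by the edge and $Q$, and ends on $\p\cC$;
\item the seed rays, which continue the carrier and control edges backward from their gates.
\end{itemize}
The \emph{outer part} of a seed ray precedes its gate by a time at least $\la^{1.79}L_n$. On each edge heading for a gate of generation $n$ we mark a \emph{converter} at time $-C_2D_n$, with $C_2$ a large absolute constant. Gates and converters are called \emph{sites}.

Let $\cP_n$ be the plane spanned by $Y_n$ and its $Q$, that is, by $(1,-f_n)$ and $(2,\beta e_{n-1})$. Let $\pi_n$ be the Euclidean projection onto its orthogonal complement. We say that $n'$ \emph{serves} $n$ if $\la^{1.81}\le K^{n-n'}\le\la^{1.82}$. The \emph{supplier} of $n$ is the largest such $n'$ with $n-n'\equiv1$ mod $3$. The slabs of generation $n$ will be level sets of a linear form $\nu$ which vanishes on the plane of the supplier. In coordinates along $\bar e_{n-1},\bar e_n,\bar e_{n+1}$ we can take
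\[
\nu=t+(x_1+x_2)/\sqrt2-2x_3+O(1/K).
\]
Up to $O(1/K)$, the edges through the sites have the directions $(1,\pm1,0,0)$, $(1,0,\pm1,0)$, $(\sqrt2,0,-1,-1)$ and $(5,4,3/\sqrt2,3/\sqrt2)$. The form $\nu$ is positive on all of them, so all waves cross a slab in the same sense.

\begin{lem}\label{lem:net}
The $e_n,f_n$ can be chosen so that the following holds for large indices.
\begin{enumerate}
\item[(a)] If $x,y$ lie on different edges, then $|x-y|$ is at least $\delta$ times the distance from $x$ to the set consisting of $0$ and any common gate. Here $\delta$ belongs to the earlier generation.
\item[(b)] If $X=0$, or $X$ is a site of a generation served by $n'$, then $|\pi_{n'}(y-X)|\ge\delta|y-X|$ for all $y$ on edges of generation at least $n'+10$.
\item[(c)] Call $x\in\cC^+$ in stage $n$ \emph{covered} if its distance from the outer seed rays is at least $\la^{1.78}L_n$. For each covered $x$ there is an $n'$ serving $n$ such that $|\pi_{n'}(y-x)|\ge\frac\delta2|y-x|$ for all $y$ on outer seed rays of generation at least $n'+10$.
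\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta_n=\exp(-\ell^{3/2})=\la^{-o(1)}$. For even $n$ choose $e_n$ uniformly in the cap of radius $\eta_n$ about $\bar e_n$. This determines the odd ones. Choose $f_n$ uniformly on an arc of length $\eta_n$ nearest to its limit position. Only $\la^{o(1)}$ indices $j$ have $\eta_j\ge\la^{-3}$. Up to relative errors $\la^{-2}$, the later edges therefore fall into $\la^{o(1)}$ classes under dilation. By the Borel--Cantelli lemma we may discard events of probability $\la^{-c}$ for each class.

(a) Consider first the unperturbed network, which is invariant under dilation by $K^3$. Carrier edges from $X_n^+$ and $X_n^-$ lie on opposite sides of $e_n^\perp$ until they reach the next gates. After a gate of generation $n$ they leave $\cC$ within a distance $O(D_{n+1})$, and so do its idler edges. Hence these edges meet only at gates.

A seed ray of generation $n$ stays within $2D_{n+1}$ of $\p\cC$. Away from its own gate, it can thus approach the edges just considered only near the points where they leave $\cC$, beside a gate of generation $j\le n-3$, $j\equiv n$ mod $3$. Beside $X_j^+$ these points have directions $e_j$ and $e_j\pm e_{j-1}/K$, up to $O(K^{-2})$. The seed rays have directions $e_j\pm e_{j+1}/K$ and $e_j-f_{j+1}/K$, and miss them. The case of $X_j^-$ is symmetric.

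It remains to separate seed rays and control edges of congruent generations from each other and from the gates $Y_j$. Their directions differ by $\la^{-0.0005}$, except with probability $\la^{-c}$. Those attached to the $Y_j$ lie on generators of $\p\cC$. Those attached to $X_j^\pm$ keep a distance comparable to $D_{j+1}$ from $\p\cC$, with absolute constants. This gives (a).

(b) Fix a plane $\mathcal R$. Its determinant with $\cP_{n'}$ is proportional to $\langle a,2f+\beta e\rangle+\langle b,e\times f\rangle$, where $(e,f)=(e_{n'-1},f_{n'})$ and $|a|+|b|\simeq1$. This does not vanish identically on orthonormal pairs. By \eqref{remez}, $|\pi_{n'}v|\ge2\delta|v|$ on $\mathcal R$, except with probability $\la^{-c}$. By (a), the directions of the vectors $y-X$ lie within $\la^{-1}$ of $\la^{o(1)}$ planes, and these are independent of $(e,f)$.

(c) Seed rays with $|y|\ge10|x|/\delta$ throughout are handled by (b) with $X=0$. The others are independent of the pairs $(e,f)$ of the indices serving $n$. As in (b), a given $n'$ fails for a given $x$ with probability at most $\la^{-c}$. Indices five apart are independent, and their number tends to infinity. So we can sum over a $\la^{-1}D_n$-net of points $x$.
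\end{proof}

\subsection{Sets of directions}\label{sec:shapes}
A \emph{shape} is a finite subset of $S^2$ of one of three kinds. The first is a single vector $\om_*$.

The second is a \emph{cluster}. Near $\om_*$ choose $J_0$ vectors $\om_3$, with polar coordinates $(\vartheta,\phi)$. They form a fine grid in the annulus $c_*\la^{-1.8}\le\vartheta\le2c_*\la^{-1.8}$, where $c_*$ is small and absolute. Put
\[
\om_{1,2}=\tfrac16(\om_*+5\om_3)\pm v,\qquad v\perp\om_*+5\om_3,\qquad |v|^2=\tfrac5{18}(1-\cos\vartheta),
\]
where $v$ makes an angle $\psi\approx\pi/2$ with the plane of $\om_*,\om_3$. These are unit vectors satisfying \eqref{rel}. The $\om_1$ and the $\om_2$ form nearly similar copies of the grid. We may perturb all angles by a small fixed relative amount.

The third is a \emph{bundle}. Let $d=\lceil\ell^6\rceil$, let $\alpha\simeq\la^{-1.86}$ be the reciprocal of an integer, and put $\zeta_j=i\alpha(0.49)^j$. Let $R,R'$ be polynomials of degree $2p+1$ with constant term $1$. Their other coefficients are parameters in $[1,2]$. For sign vectors $\epsilon,\epsilon'\in\{\pm1\}^d$ with $\epsilon_1=1$ put
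\[
\Phi_\epsilon=\prod_{j\le d}R(\epsilon_j\zeta_j),\quad \Phi'_{\epsilon'}=\prod_{j\le d}R'(\epsilon'_j\zeta_j),\quad
\om_{\epsilon\epsilon'}=\Big(\frac{\Phi'_{\epsilon'}\operatorname{Re}\Phi_\epsilon}{|\Phi'||\Phi|},\frac{\operatorname{Im}\Phi_\epsilon}{|\Phi|}\Big)\in\mathbb C\times\R .
\]
The moduli $|\Phi|,|\Phi'|$ do not depend on the signs. The bundle has $J=2^{2d-1}$ elements, but they generate a lattice of rank only $\ell^C$. Moreover, $\arg R(\zeta_j)$ is geometric in $j$ up to factors $1+O(\alpha)$, and $\log2/\log(1/0.49)>0.97$. Hence
\begin{equation}\label{frost}
\text{a cap of radius $\varrho\alpha$, $\varrho\ge\la^{-2}$, contains at most $C\varrho^{1.94}J$ elements.}
\end{equation}

\begin{lem}\label{lem:shape}
The parameters can be chosen as follows. Let $\bw=\sum m_\om\om$ be an integer combination with $\sum|m_\om|\le H$, let $m=\sum m_\om$, and let $j\in K_1^{-1}\Z$. Each of $|\bw|$, $\big||\bw|-|j|\big|$ and, except for bundles, $|\bw\times\om_*|$ is zero or at least $(2H)^{-\ell^C}$.

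If $\bw=0$, then $m=0$. A nontrivial relation is generated by \eqref{rel} in a cluster, and involves more than $p+1$ vectors in a bundle. If one of the other two quantities vanishes, then $\bw=m\om$ for some $\om$ in the shape.
\end{lem}

\begin{proof}
After squaring and clearing denominators, we have $(2H)^{\ell^C}$ polynomials in the parameters. They have degree at most $\ell^C$ and coefficients in $\Z[\sqrt5]$ of height at most $H^C\La$. By \eqref{remez} it suffices to find those which vanish identically.

In a cluster write $\bw=a\om_*+\sum(b\om_3+cv)$. Each nonzero summand has a nonzero component orthogonal to $\om_*$, and can be rotated about $\om_*$ on its own. This settles $\bw$ and $\bw\times\om_*$, and shows that $|\bw|$ is constant only if at most one triple occurs. Varying $\psi$ and $\vartheta$ then gives $c(b-5a)=0$ and $36ab=5c^2$. Thus $\bw$ is a rational multiple of one $\om$, and the factor is $m$ because relations have sum zero.

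In a bundle, any $2p+2$ distinct $\Phi_\epsilon$ are linearly independent as polynomials in the parameters. Indeed, a complex $R$ with suitable roots among the $\pm\zeta_j$ annihilates all but a chosen one. Since $2\operatorname{Re}\Phi_\epsilon=\Phi_\epsilon+\Phi_{-\epsilon}$, any $p+1$ vectors are independent. Let
\[
F=\sum m_\om\Phi'_{\epsilon'}\operatorname{Re}\Phi_\epsilon,\qquad F_1+iF_2=\sum m_\om\Phi_\epsilon .
\]
Both have constant term $m$, so $\bw=0$ implies $m=0$. If $|\bw|=|j|\ne0$, then $F\bar F=(j^2|\Phi|^2-F_2^2)|\Phi'|^2$. The $R'(\pm\zeta_i)$ are distinct irreducible polynomials in the parameters, so unique factorization gives $F=F_1\Phi'_{\epsilon'}$ for some $\epsilon'$. Then $|F_1+iF_2|^2=j^2|\Phi|^2$, and in the same way $F_1+iF_2=m\Phi_\epsilon$. Here $\epsilon_1=1$, since $R(\zeta_1)$ divides the left side.
\end{proof}

\subsection{The beams}
From now on beams are future null vectors. We define them recursively, starting from carriers of equal frequency in some fixed generation. At a gate let $k_*^\pm$ be the main beams arriving from $X_{n-1}^\pm$. The pumps are
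\[
\xi_\pm=K_1k_*^\pm\ \text{ at }X_n^\pm,\qquad \xi_+=k_*^+,\ \ \xi_-=3k_*^-\ \text{ at }Y_n,
\]
and $Q=\xi_++\xi_-$. For each outgoing carrier or control edge put $Q'=Q+\varpi\nu$. We identify $\nu$ with a vector, and the small offset $|\varpi|\le\la^2/L_n$ is fixed in Section~\ref{sec:slab}. A shape placed in the rest space of $Q'$ defines a \emph{group} of signals and idlers,
\[
k=\tfrac12\big(Q'+\sqrt{Q'^2}\,\om\big),\qquad \tilde k=Q'-k .
\]
We point $\om_*$, or the mean of a bundle, along the edge, and then apply an independent random rotation of size $\la^{-3}$.

An edge to $X_{n+1}^\pm$ carries a cluster, and an edge to $Y_{n+1}$ carries a single beam. These signals are the \emph{carriers}. The control edge carries one bundle for each site which $n$ supplies, and one single \emph{background} beam. These are the \emph{control beams}. All beams on one edge form a \emph{family}. We adjust each $\nu$ so that it annihilates the control edge and the vector $Q'$ of the supplier exactly.

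The reciprocal of an outgoing frequency $k_*^0$ is a combination of the two incoming reciprocals with nearly equal positive weights. The main carriers heading for generation $n$ therefore have a common frequency $N_n$, up to factors $1+O(\la^{-2})$, and $Q$ has the direction given earlier to this accuracy. Also $N_{n+1}/N_n=K_1(1+O(1/K))$. Hence the number of wavelengths in a packet satisfies
\[
e^{cn}\le M:=N_nL_n\le e^{Cn},\qquad\text{so that}\quad \La=P^{o(1)},\quad P^{\ell^C}=M^{o(1)} .
\]

A collection of families is \emph{admissible} in stage $n$ if it consists of control families from the last $\ell^3$ generations, together with either one other family or all families at one gate of generation $n$. An integer combination $q$ of their beams is \emph{resonant} if it reduces to some $mk$, $m\in\Z$, by the relations within groups and the rule $k+\tilde k\sim\xi_++\xi_-$. These reductions preserve the parity of the sum of the coefficients.

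\begin{lem}\label{lem:res}
Almost surely, the following holds for large $n$. If $q$ is a nonresonant sum of $H\le P^5$ terms $\pm k$ from an admissible collection, then $|q^2|\ge(2H)^{-\ell^C}N_n^2$. If $q$ is resonant, then the direction sum $\bw$ vanishes in all groups but at most one.
\end{lem}

\begin{proof}
The offsets change $q^2$ by at most $M^{-1/2}N_n^2$, so we ignore them. A group contributes a multiple of its $Q$ and a multiple of its rotated $\bw$, in which idlers count with a minus sign. Call it active if $\bw\ne0$. Among the vectors $Q$ involved, only that of the present gate depends on the rotations involved, and only on those of the two incoming groups. We say that a quantity is \emph{large} if it exceeds $(2H)^{-\ell^C}$, in units of $N_n$. There are $(2H)^{\ell^C}$ vectors $q$. By \eqref{remez} we may thus assume that each of the polynomials in the rotations considered below is large if its maximum over all rotations is.

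Suppose that some group is active. Choose one, not incoming if possible, and let $q'$ be the contribution of the others. If $q'\wedge Q$ is large, where $Q$ belongs to the chosen group, then rotating this group shows that $q^2$ is large. This is the case whenever another active group has a rotation on which $Q$ does not depend, since $q'$ then ranges over a sphere of large radius.

Otherwise, either no other group is active, or the chosen group is outgoing and only incoming groups are active besides it. In the second case we rotate these about their $\om_*$. By Lemma~\ref{lem:shape}, $q'\wedge Q$ is large unless $q'=m_+k_*^++m_-k_*^-$ is parallel to $Q$. We are left with $q=\frac12(jQ+\sqrt{Q^2}\,\bw)$, $j\in K_1^{-1}\Z$. By Lemma~\ref{lem:shape} again, either $q^2$ is large or $q$ reduces to a multiple of a signal or an idler. The last assertion is understood after multiples of $Q$ have been moved to the chosen group.
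\end{proof}

\section{The profile equations}\label{sec:prof}

In stage $n$ we measure lengths in units of $L_n$ and $u$ in units of $(N_n/L_n)^{1/(2s)}$. The equation becomes $\Box u+Mu^p=0$. The carriers will have amplitude $A$, where
\[
A^{2s}=\la^{1.1-s}\le\la^{-1.9}.
\]
Over a flight of length $O(\la^{1.8})$ their self-interaction is then $O(\la^{-0.1})$. A function is \emph{negligible} if its derivatives of each order $j$ are at most $C_j\exp(-P^{1/2})$ in stage $n$.

\subsection{Norms}
Given a finite set of vectors, called a frame, and weights with $w_0=1$ and $w_j/w_{j-1}$ nonincreasing, put
\[
[F]=\sum_{j\ge1}\frac{w_j}{j!}\sup|\p_{v_1}\cdots\p_{v_j}F|,\qquad \|F\|=\sup|F|+[F].
\]
The suprema run over the frame and the region considered. For the modes $U_{[k]}=(U_{mk})_m$ of a beam, the absolute value is $\sum_me^{\sigma|m|k^0/M}|U_{mk}|$. These are algebra norms. Composition with a bounded analytic map of radius $\varrho$ multiplies seminorms below $c\varrho$ by at most $C/\varrho$.

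Let $r=\la^{-C_0}$ with $C_0$ large, and $j_0=\lceil\ell^3\rceil$. Unless otherwise stated, $w_j/w_{j-1}$ equals $\la^{-0.01}$ for $j\le j_0$ and $r^2/j$ for $j>j_0$. The norm $\|\cdot\|'$ is the same sum cut at $j_0/2$. The norm $\|\cdot\|_*$ uses the standard basis and $w_j=r^j/j!$, where $r$ may be reduced by an absolute factor during a stage. For bounded frames,
\begin{equation}\label{norms}
\|\p_vF\|'\le\la^{0.02}\|F\|,\qquad \|F\|\le J^{o(1)}\|F\|_* .
\end{equation}
We use two further facts.

(N1) If the frame is halved and the weights of generation $n+1$ are used, the new norm is at most $\|F\|'+\la^{-C}\|F\|$ for any fixed $C$. This is because $2^{-j_0/2}$ is smaller than every power of $\la$.

(N2) If $\p_\xi F=|\xi|F_1$ and $\xi$ is uniformly transversal to a hyperplane, then on that hyperplane the norm of $F$ in a full frame is at most twice the sum of its tangential norm and the norm of $F_1$. The new frame is smaller by an absolute factor. To see this, add a short transversal vector to the frame and express one derivative along it by the equation.

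\subsection{The system}
We look for $u_a=U+V$, where $U=\sum U_\xi(x)e^{i\xi\cdot x}$ is a real sum over the modes $\xi=mk$, $|m|\le P^3$. Here $P$ belongs to the generation of $k$. In a product we write each resonant term with frequency exactly $mk$, and move the offsets into its amplitude. Let $(F)_\xi$ be the resulting coefficient of $e^{i\xi\cdot x}$.

A family has aperture $\alpha=O(\la^{-1.8})$, or $O(\la^{-1.86})$ if it leaves a gate $Y_n$. Its \emph{cone} is the convex cone generated by the null directions within twice that angle of its edge. We let $\cS$ act on its amplitudes by convolution with a kernel supported in this cone, within $P^{-10}$ of the vertex. The kernel has integral one, vanishing moments of orders $1,\dots,P$, and derivatives of order $j\le P^2$ bounded by $P^{C(j+1)}$. Such a kernel is a tensor product of one-dimensional ones. For these, take a cutoff on $[0,1]$ equal to $1$ on $[P^{-3},1-P^{-3}]$, and multiply it by the polynomial of degree $P$ which represents evaluation at $0$ for that weight. Markov's inequality gives the bounds.

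The corrector $V$ solves $\Box V+M(\cS U+V)^p=0$ on the nonresonant frequencies. We iterate this equation using
\[
\Box^{-1}(ae^{iq\cdot x})=-\sum_{j\ge0}(q^2)^{-j-1}\big((\Box+2i\p_q)^ja\big)e^{iq\cdot x},
\]
and keep the terms with at most $P$ factors $1/q^2$. For $P$ we use the earliest generation occurring in the term. By Lemma~\ref{lem:res} each factor gains $M^{-1+o(1)}$, as long as $\|U_{[k]}\|_*\le\La$. The \emph{profile system} is
\begin{equation}\label{sys}
2i\p_\xi U_\xi+M(U^p)_\xi=Mf_\xi:=-\Box\cS U_\xi-M\big((U+V)^p-U^p\big)_\xi .
\end{equation}
In each stage this is a finite system of transport equations with a causal smoothing perturbation, and $\|f_{[k]}\|_*\le M^{-0.9}$. It can be solved forward in $\cC^+$ as long as the bounds persist.

The residual $\Box u_a+Mu_a^p$ consists of terms containing $(1-\cS)U$, terms beyond the truncation of $V$, and harmonics above $P^3$. If $\|U_{[k]}\|_*\le\La$, all three are negligible.

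\subsection{The slabs}\label{sec:slab}
At a site $X$ put $z=\nu(x-X)$ and $\ka_\xi=\nu(\xi)/M$. At a converter we normalize $\nu$ by $\ka_{k_*}=1$ and take $G,T$ from Lemma~\ref{lem:conv}. On the edges from $X_{n-1}^+$ and $X_{n-1}^-$ to $Y_n$ we use the idle and the tripling version, respectively. At a gate we take $G=1$ and $T=n^2$. Define $\rho_0(z)$, $\mu(z)$ and $\tau$ by
\[
\mu'=\tfrac12p!!\,\rho_0^s,\quad\mu(0)=0,\quad\tau=\mu/\la,\qquad \rho_0=s\la A^2/G\quad\text{for }0\le\tau\le T .
\]
Outside this interval, cut off $\sqrt{\rho_0}$ within a distance $\la^{-1.1}$. Then $\sqrt{\rho_0}$ is Gevrey on the scale $\la^{-1.1}$, and $dz/d\tau\simeq\la^{-0.1}$.

For a beam $k$ of the bundle assigned to $X$, project $\nu$ orthogonally to $\om$ in the rest space of $Q'$. This gives a form $\nu_k$. Complete it by a form $\eta_k$ to a uniformly independent pair annihilating $k$ and $\tilde k$. In the units of $X$, put
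\[
\chi_k(x)=\big(\rho_0(\nu_k(x-X))/2\big)^{1/2}\,\psi\big(\eta_k(x-X)/n^3\big),
\]
where $\psi$ always denotes a cutoff equal to $1$ near $0$. We have $\nu_k-\nu=O(\la^{-1.86})$, and the mean of $\nu_k-\nu$ is $O(\la^{-3})$. Taylor's formula gives, in the frame tangent to the slab,
\begin{equation}\label{taylor}
\Big\|\frac2J\sum_k\chi_k^2-\rho_0\Big\|\le\la^{-0.4}A^2\qquad\text{on }|x-X|\le n^2 .
\end{equation}

For the background beam of $Y_{n'}$, let $\chi_k$ be constant along $k$ and $\tilde k$, and a sum of standard bumps $\exp(-1/(1-|y|^2))$ in the transversal variables. For each $n$ served by $n'$ we use bumps of radius $\la^{1.77}L_n$, centered on a net of the points to which Lemma~\ref{lem:net}(c) assigns $n'$. Thus every covered point has $\chi_k\ge c$ for some background beam.

Suppose that the control beams have size $\la^CJ^{-1/2}$, and let $\rho=\sum|U_\xi|^2$ be summed over all their modes. Away from their own gate, any $p+1$ of them are independent of each other and of the remaining beams, by Lemmas~\ref{lem:shape} and~\ref{lem:res}. In $(U^p)_\xi$ they therefore occur in conjugate pairs, up to $O(\la^C/J)$, and $2j$ such factors give $(2j-1)!!\rho^j$. This has two consequences. First, a control mode solves
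\begin{equation}\label{weak}
2i\p_\xi U_\xi+W_0U_\xi=Mf_\xi+O\big(M\la^CJ^{-1}|U_{[k]}|\big),\qquad W_0=pM(U^{p-1})_0\in\R .
\end{equation}
So $|U_\xi|^2$ is constant along $\xi$ up to $\la^CJ^{-2}$, also in $\|\cdot\|_*$.

Second, for the other modes put $U_\xi=Aa_\xi e^{i\mu/\ka_\xi}$, and suppose that $\|\rho-\rho_0\|\le\la^{-0.08}A^2$. The linear term cancels, and for $0\le\tau\le T$ we get
\begin{equation}\label{slab}
\ka_\xi\big(\p_\tau+O(\la^{-0.1})\nabla_{\rm tan}\big)a_\xi=\frac i3G\sum e^{i\la\tau\Delta+i\varpi'z}a_{\xi_1}a_{\xi_2}a_{\xi_3}+\mathcal R_\xi(a)+O(M^{-0.8}).
\end{equation}
The sum runs over resonant triples, and $\varpi'$ is the offset of the triple; constant phases are absorbed in the amplitudes. The derivative $\p_\tau$ is taken along the $t$-axis. The polynomial $\mathcal R$ has coefficients of norm $O(\la^{-0.08})$. It absorbs the terms of higher degree and the variation of $\ka_k$ within a family. Outside the slabs, the right side has integral $O(\la^{-0.07})$ along the rays.

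At a gate, let $b_\pm$ and $I^0$ be given by the values $a^1(1)$ on the two main beams. We choose $\varpi=O(\la^{1.1})$ so that the term coupling $(k,\tilde k)$ to $(\xi_+,\xi_-)$ is stationary when all amplitudes rotate at the rates given by these reference values. It is enough to compute $\varpi$ without the random rotations of the groups at this gate. Once the reference rotation is removed, the trivial terms and the terms coupling these pairs are exactly \eqref{amp}.

\subsection{The targets}
On the hyperplane $z=0$ of a gate $X$ fix a cutoff $0\le\chi\le1$, equal to $1$ on a set $\Omega$ and supported in its double. For $Y_n$ the set $\Omega$ is the unit ball about $X$. For $X_n^\pm$,
\[
\Omega=\{|x-X|\le1,\ |(1,\mp e_n)\cdot(x-X)|\le C_1/K\},
\]
with $C_1$ large and absolute. Translate $\chi$ along an incoming edge to the hyperplane of its converter. The \emph{target} $U_k^0$ of a carrier equals $Aa_k^0\chi$ there and is constant along $k$.

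\begin{lem}\label{lem:target}
On the hyperplane of the gate which emits them, and in the units of that gate, the targets are supported in the interior of $\Omega$ and satisfy
\begin{equation}\label{load}
\sum_k|U_k^0|^2\le CK^{-1/24}K_1^{-2}A^2
\end{equation}
with $C$ absolute. On the hyperplane of the receiving gate, the four sets obtained by carrying $\operatorname{supp}\chi$ from the converter along the beams in \eqref{rel} are disjoint.
\end{lem}

\begin{proof}
On the first hyperplane the supports have diameter $C/K$. Their centers lie within $o(1)$ of the plane Minkowski orthogonal to the edge. For a cluster they form three fine grids of size comparable to $c_*$ in that plane. This gives the inclusion.

The slab form of the receiving gate is not a combination of its incoming and outgoing directions. The second condition defining its $\Omega$ therefore restricts to a nondegenerate one on this plane. The centers whose supports contain a given point thus lie in a rectangle with sides $C/K$ and $C/K^2$, and make up a fraction at most $CK^{-3}$. In the original units, $A^2$ grows by a factor at most $C(KK_1)^{1/s}\le CK^{17/24}$ per generation. As $K_1^2=K^{9/4}$, this proves \eqref{load}.

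The four directions in \eqref{rel} differ by $cc_*\la^{-1.8}$. The four sets have bounded diameter and are displaced by $cc_*C_2$, which proves the last claim.
\end{proof}

The negative exponent in \eqref{load} expresses supercriticality. The next generation needs only a small fraction of the energy of the pumps.

\subsection{The seeds and the supports}
Each outgoing family starts as a seed, which has to be traced back to the initial time.

\begin{lem}\label{lem:seed}
Consider a carrier or control family leaving a gate $X$ at time $t_X$. Let $\beta_k$ be constant along $k$, supported within $O(1)$ of $X$ on $z=0$, with $\|\beta_k\|_*\le\varepsilon$, where $e^{-Cn^2}\le\varepsilon\le e^{-cn^2}$. For $t\le t_X-\la^{1.79}/2$ there is a solution of \eqref{sys} for this family alone, up to negligible errors, of size $e^{Cn}\varepsilon$. It is supported within $C/P+C\alpha|x-X|$ of the supports of the $\beta_k$. For $t\ge t_X-2\la^{1.79}$ it differs from $\sum\beta_ke^{ik\cdot x}+{\rm c.c.}$ by $M^{-0.9}\varepsilon$ in $\|\cdot\|_*$.
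\end{lem}

\begin{proof}
Let $E_0$ be the advanced fundamental solution of $\Box$, and $E=\zeta E_0$. The cutoff $\zeta$ equals $1$ on the reflected cone of the family and on the ball of radius $P^{-2}$, and is supported in the doubled sets. On the support of $(1-\zeta)E_0$, the phase $\xi\cdot y$ has derivative at least $cM\alpha^2$ along the generators. We integrate by parts $P$ times. It follows that $E-E_0$ is negligible on functions $ae^{i\xi\cdot x}$ with $\|a\|_*\le M^C$ which vanish after $t_X$.

Let $\eta(t)$ pass from $1$ to $0$ in the unit interval after $t_X-\la^{1.79}/2$. Iterate
\[
U_\xi e^{i\xi\cdot x}=E*\Big[\big(2i\beta_\xi\p_\xi\eta-\eta M((U+V)^p)_\xi\big)e^{i\xi\cdot x}\Big]
\]
$P$ times. Convolution commutes with derivatives of the amplitudes and has norm $e^{Cn}$ back to the initial time. So each step gains $e^{-cn^2}$, and the supports are as stated. Finally, ten steps of the usual WKB expansion show that the first iterate is $\eta\beta_\xi+O(M^{-0.9}\varepsilon)$ over times $\la^C$.
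\end{proof}

We use this solution up to time $t_X-\la^{1.79}$, and call it the \emph{outer seed}. From then on we solve \eqref{sys} forward, switching off the negligible error within one unit of time.

Call a term in \eqref{sys} \emph{foreign} if it has no factor from the family of $\xi$. At a gate, pair the two incoming families, and pair each outgoing family with its idlers. By Lemma~\ref{lem:res}, a foreign term contains the partner family and both members of another pair. We modify \eqref{sys} by cutting off the foreign terms between the times $t_X+n$ and $t_X+2n$.

\begin{lem}\label{lem:supp}
As long as the bounds of Proposition~\ref{prop:main} hold, this modification is negligible, and the supports in $\cC^+$ are as follows.
\begin{enumerate}
\item[(i)] A family leaving $X_n^\pm$ stays within $O(1)$ of the strip swept out by translating its edge a distance $O(n)$ along $Q$.
\item[(ii)] A control family stays within $O(1)$ of its edge, and within $O(\la^{-0.06})$ of the supports of its $\chi_k$, in the units of its gate.
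\item[(iii)] Outer seeds meet no other family, and the families present at any point are admissible. Carriers and idlers meet $\operatorname{supp}\chi_k$, for $k$ in a bundle, only at the gate emitting it and within $O(n)$ of the site assigned to it.
\end{enumerate}
\end{lem}

\begin{proof}
Terms which are not foreign keep a family within the forward translates of its support by its cone. A foreign term creates it only where its partner is present. Up to time $t_X+2n$, each outgoing pair therefore stays in a cylinder of bounded cross-section about the plane spanned by its edge and $Q$. It spreads transversally at the rate $O(\alpha)$.

Let $X=X_n^\pm$. By induction, the incoming strips lie near planes which, in the unperturbed network, are orthogonal to $e_{n+1}$ and do not contain $Q$. The outgoing planes meet $e_{n+1}^\perp$ only along $Q$. So the strips meet the cylinders in a bounded set. Inside the cylinders, the incoming pair thus stays within $O(1)$ of the plane of $\xi_\pm$. Any two of these planes intersect along $Q$. Hence all foreign terms lie within $O(1)$ of $X+\R_+Q$.

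Let $y(t)$ be the largest amplitude $|a|$ in a fixed neighborhood of this half-line. For $t\ge t_X+C$ the original packets and the slab have been left behind, and all rays enter with zero amplitude. Hence $y(t)\le\la^{-1}\sup_{[t-C,t]}y^3$, and $y\le\exp(-e^{cn})$ after time $t_X+n/2$. Derivatives follow by interpolation. This proves (i) and the first claim.

At $Y_n$, the part of the cylinder which the outgoing pair can reach in $\cC^+$ is within $O(1)$ of the control edge. It meets the incoming strips in a bounded set. The flight spreads the support by $C\alpha\la^{1.8}$, which gives (ii). In the units of a generation served, this is at most $C\la^{1.76}$. It is less than the margin $\delta\la^{1.78}/2$ in Lemma~\ref{lem:net}(c), and so is the radius of the bumps. Thus (iii) follows from Lemma~\ref{lem:net}. That lemma also keeps the supports away from $\cP_{n'}$, so the control family of $Y_{n'}$ leaves $\cC^+$ within $O(\ell^2)$ generations.
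\end{proof}

\section{Passing from one generation to the next}\label{sec:ind}

\begin{prop}\label{prop:main}
For large $n_0$ the seeds can be chosen so that the profile system has a solution in $\cC^+$ from stage $n_0$ on, with the following bounds.
\begin{enumerate}
\item[(i)] At the start of each stage the carriers satisfy $\|U-U^0\|\le\la^{-0.01}A$ in the standard frame. Their amplitudes, and those of their idlers, remain $O(A)$.
\item[(ii)] Within $n^2$ of a site, the intensity of the bundle assigned to it satisfies $\|\rho-\rho_0\|\le\la^{-0.08}A^2$ in the tangential frame.
\item[(iii)] For all beams $\|U_{[k]}\|_*\le\la^C$. For control beams and their idlers $\|U_{[k]}\|_*\le\la^CJ^{-1/2}$, and $|U_{[k]}|\le\la^CJ^{-1/2}\chi_k+M^{-1/2}$.
\item[(iv)] The background beam of $Y_{n'}$ satisfies $|U_k|\ge\la^{-C}J^{-1/2}\chi_k-M^{-1/2}$ within $cL_{n'}$ of the origin.
\end{enumerate}
\end{prop}

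We begin stage $n_0$ with $U=U^0$ for the carriers. For the control beams of earlier gates we take $U_k=J^{-1/2}\chi_k\psi$, with $\psi$ carried along $k$ from the hyperplane of the gate. We switch on $f$ during the first unit of time, and then discard that interval.

The proof is a bootstrap in $t$. All integrations below run forward in $t$, so they can be restricted to $\cC^+\cap\{t\le t^*\}$. By (iii) and \eqref{norms}, the background beams, and the bundles outside the supports of their $\chi_k$, contribute only $J^{-1/2}$ to $\rho$.

\subsection{The converters}
By (i), the carriers reach the converter with $\|a-\chi a^0\|\le C\la^{-0.01}$. Here $T=O(1)$. We differentiate \eqref{slab} tangentially and apply Gronwall's inequality, which gives $[a]\le C\la^{-0.01}$ as long as $a$ is bounded. The transport term is then $O(\la^{-0.08})$. So at each point of the hyperplane, $a$ solves \eqref{ode} up to this error.

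The averaged solution solves the integrated form of \eqref{ode} up to $O(1/\la)$. This follows by integration by parts. The divisors are rational numbers with denominators polynomial in the harmonics, and these are absorbed by the weight $e^{2\sigma|m|}$. Hence $a=a^1(\chi)+O(\la^{-0.01})$ at the exit. By (N2), this bound and the seminorm bound are carried along the rays to the gate, in a frame of absolute size.

\subsection{A linear estimate at the gates}
At a gate we give signals and idlers the weight $e^{\gamma(T-\tau)}$, where $\gamma$ is the growth rate of their family. Every term in their equations, including $f$, contains a factor with the same weight.

We first define a \emph{model solution}. Take the incoming amplitudes at time $t_X-2\la^{1.79}$ and transport them freely to $z=0$. At $X_n^\pm$, apply Lemma~\ref{lem:amp} at each point of this hyperplane. For $y_k$ we take $U_k^0/A$, multiplied by the constant phase which makes $U_k=U^0_k$ after the slab. On $\Omega$ the hypotheses hold by \eqref{top} and Lemma~\ref{lem:target}, if $K$ is large. Where the targets vanish, we take zero signals and let the incoming modes rotate.

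The initial values of the model signals, continued along the rays, are the $\beta_k$ in Lemma~\ref{lem:seed}. This choice is not circular, since the outer seed has not met any other wave.

At $Y_n$ the model signals are instead infinitesimal. They solve the linear equations, do not act on the pumps, and start from $e^{-\gamma T}\psi$, with $\psi$ supported in $\Omega$. Their modulus at $\tau=T$ is $\psi/2+o(1)$.

\begin{lem}\label{lem:lin}
Suppose that $a$ is within $\la^{-0.01}$ of the model solution in the weighted supremum norm. Then the linearization of \eqref{slab} at $a$ has a propagator bounded by $T^C$ in that norm. The same holds without the transport term.
\end{lem}

\begin{proof}
By \eqref{gap}, the collinear terms with $|m|\le\la^{1/5}$ are removed by a cubic substitution within $O(\la^{-1/5})$ of the identity. This involves no derivative, because all modes of a beam have the same velocity. For larger $m$ these terms are $O(\la^{-1/5})$, on account of the factor $\ka_\xi$. By Lemma~\ref{lem:target}, at each point at most one beam of an incoming relation \eqref{rel} exceeds $C\la^{-0.01}$. So the merging terms have linearization $O(\la^{-0.01})$. Terms with two signal or idler factors are $O(e^{c(\tau-T)})$.

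Put $e(\tau)=C\la^{-0.01}+Ce^{c(\tau-T)}$. Up to $O(e)$, there remain the trivial terms and the coupling of $(mk,m\tilde k)$ to $(m\xi_+,m\xi_-)$. The trivial terms are rotations at rates which depend only on the intensities $|a_\xi|^2$. After the amplitudes are scaled by $\sqrt\ka$, the coupling has strength at most $\gamma+O(e)$ at \emph{every} point. This is \eqref{top}, or its analogue at $Y_n$.

Let $y_1$ be the size of the variation of the incoming intensities, $y_2$ that of the incoming amplitudes, and $y_3$ the weighted size of the whole variation. Integration along the rays gives, in integrated form,
\[
\dot y_1\le Cey_3,\qquad \dot y_2\le Cy_1+Cey_3,\qquad \dot y_3\le Cy_2+Cey_3 .
\]
Since $\int_0^T(1+T-\tau)^2e\,d\tau\le C$, Gronwall's inequality gives $y_3\le CT^2y_3(0)$. The same argument applies from any starting time.
\end{proof}

Every derivative of $a$ solves the linearized equation. After summation with the weights, its source is at most $C[a]^2$ plus the seminorms of the coefficients and of $f$. So in any tangential frame, for $\eta\le T^{-C}$,
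\begin{equation}\label{semi}
[\text{data}]+[\text{coefficients}]+M^{-1/2}\le\eta\quad\Longrightarrow\quad[a]\le T^C\eta .
\end{equation}
The same argument applies to the difference of $a$ and a tangential translate. Note that $T^C=\la^{o(1)}$.

\subsection{The new carriers}
By \eqref{semi} and the analyticity in Lemma~\ref{lem:amp}, both $a$ and the model solution have seminorm $\la^{-0.01+o(1)}$. We compare them in the weighted norm $\|\cdot\|'$, after the cubic substitution. The transport term, $\mathcal R$, and the difference of the data are $O(\la^{-0.07})$, by \eqref{norms}. The incoming merging terms have two small factors at each point, and so are $\la^{-0.02+o(1)}$. All other terms missing from \eqref{amp} contain a higher harmonic of a signal or idler, and vanish on the model solution. Lemma~\ref{lem:lin} without transport gives
\[
\|a-a^{\rm model}\|'\le\la^{-0.02+o(1)} .
\]
This improves the assumption of that lemma and closes the bootstrap in the slab.

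After the slab, $(U-U^0)/A$ is therefore $\la^{-0.02+o(1)}$ in $\|\cdot\|'$ and $\la^{-0.01+o(1)}$ in $\|\cdot\|$, for the new carriers. By (N1) and (N2) it is $\la^{-0.02+o(1)}$ in the full norm of generation $n+1$, in a frame of absolute size. The unit frame of the next stage has size about $1/K$, and the flight adds $O(\la^{-0.07})$. This proves (i) for $n+1$. Note that the error of the incoming carriers enters only quadratically, since the seeds were adjusted to it.

\subsection{The new control beams}
At $Y_n$ we take the seeds $\beta_k=c_kJ^{-1/2}e^{-\gamma T}\chi_k\psi$, with $1\le c_k\le4$. As in \eqref{weak}, each pair $(U_{mk},U_{m\tilde k})$ solves a linear system up to relative errors $\la^C/J$. Its coefficients are $W_0$ and the coefficient of $pMU^{p-1}$ at $mQ$. Let $(\Gamma_k,\Gamma_{\tilde k})$ solve this system for $m=1$, with the actual coefficients and the seed $e^{-\gamma T}\psi$. Since $\chi_k$ is constant along $k$ and $\tilde k$, and no harmonic grows faster than $e^{\gamma\tau}$,
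\begin{equation}\label{factor}
U_k=c_kJ^{-1/2}\chi_k\Gamma_k+O\big(\la^CJ^{-3/2}\chi_k+M^{-0.7}\big).
\end{equation}
The same holds for idlers, and higher harmonics belong to the error. The error is also $\la^CJ^{-3/2}$ in $\|\cdot\|_*$.

Let $X$ be a site supplied by $Y_n$. Its unit of length is $h\simeq\la^{-1.81}$. Near $Y_n$ we have $\chi_k^2\le\la^{2.29}A^2$ for large $K$, because $1+1.81\cdot\frac{17}{24}<2.29$. A point near $Y_n$ lies in $\operatorname{supp}\chi_k$ only for $\om$ in a cap of radius $\la^{-1.75+o(1)}\alpha$. By \eqref{frost}, these beams form a fraction $\la^{-3.395+o(1)}$ of the bundle. Therefore the sums through which the new beams act on each other and on the pumps satisfy
\begin{equation}\label{small}
\sum_k\big(|U_k|^2+|U_{\tilde k}|^2\big),\quad \sum_kU_kU_{\tilde k}\ =\ O(\la^{-1.1}A^2).
\end{equation}
We count them among the coefficients of $\mathcal R$. The comparison of the preceding subsection now applies to the pumps and the $\Gamma_k$. It gives $|\Gamma_k|=\psi/2+o(1)$ after the gate. With \eqref{weak} and \eqref{factor}, this proves (iv) and the pointwise bound in (iii).

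For (ii) we need $|\Gamma_k|$ to be nearly constant. Use the weights of the generation of $X$, and a frame of three vectors tangent to the slab of $Y_n$. Two of them have length $Ch$ and are also tangent to the slab of $X$. The third has length $\la^{-1.5}h$. In this frame $\|\chi_k\|\le C\sup\chi_k$, so \eqref{small} holds in norm. All other coefficients and data have seminorm $O(h)$. By \eqref{semi}, $[\Gamma_k]\le\la^{-1.1+o(1)}$. By its version for translates, $\Gamma_k$ varies by at most $\la^{-1.09}$ over distances $Cn^2h$. These bounds persist until the beams have left the pumps.

Choose $c_k=1/|\Gamma_k|$, evaluated at time $t_{Y_n}+n$ on the ray of $k$ through its site. This is possible by Brouwer's theorem, since the right sides depend continuously on $(c_k)$ and equal $2+o(1)$. For the background beam take $c_k=1$. Modulo $k$, the three vectors dominate the tangential frame of $X$. So \eqref{weak}, \eqref{factor} and \eqref{taylor} give $\|\rho-\rho_0\|\le C\la^{-1.09}\cdot\la A^2$ near $X$. This is (ii).

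\subsection{High derivatives}
It remains to prove the norm bounds in (iii). We add to the induction that, at the start of a stage, the carriers and the functions $J|U_\xi|^2$ of the control modes have $[\,\cdot\,]_*\le r^{1/2}$.

During the stage, $\rho$ and all explicit coefficients then have seminorm at most $\la^Cr^{1/2}$, with $C$ independent of $C_0$. Write the equations in terms of the constant vector fields $\p_\xi$. The proof of \eqref{semi} then applies to all four derivatives, with $T^C$ replaced by $\la^C$. Forming the seeds costs an absolute factor in $r$. So the carriers, the idlers and the new $J^{1/2}U_k$ have seminorm $\la^Cr^{1/2}$, which is small for large $C_0$. By \eqref{weak}, the seminorm of $J^{1/2}U_k$ for an older control beam grows by at most this amount in each of its $O(\ell^2)$ stages. This gives (iii).

At the end of the stage the frame shrinks by at least one half. This absorbs the change $\la^C/J$ in the old intensities. It makes the terms of order above $j_0$ smaller than any power of $\la$. For $j\le j_0$, the derivatives of order $j$ of the new carriers and intensities are at most $\la^{Cj}$, by the last two subsections, again with $C$ independent of $C_0$. They contribute $\la^Cr\ll r^{1/2}$. This restores the hypothesis and proves Proposition~\ref{prop:main}. \qed

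\section{From the approximate solution to blow-up}\label{sec:exact}

The outer seeds have size $e^{-cn^2}$ and frequency at most $e^{Cn}$, so their sum converges in $C^\infty$. We thus have a smooth real function $u_a$ on $\cC^+\cap\{t\ge t_0\}$ whose residual is negligible. Let $\zeta$ be a cutoff on the scale $L(t)$, equal to $1$ on $\cC$ and supported in $\cC^+$, which vanishes like $e^{-1/x}$ at its edge.

The linearized potential $W=\zeta pMu_a^{p-1}$ has size up to $M\La$. The usual energy estimate would lose about $\exp(M^{1/2})$, which is far more than the accuracy of $u_a$ allows. We need the structure of $W$.

\subsection{The potential}
In stage $n$ write
\[
W=W_0+\sum_{q\ne0}W_qe^{iq\cdot x}+W' .
\]
The first two terms come from $U^{p-1}$, and now include $\zeta$. The remainder contains the corrector and the outer seeds, and satisfies $|W'|+M^{-1}|\p W'|\le\La$. Each $q$ is nonresonant, or else null with $|q|\ge M/\La$. We claim that $0\le W_0\le\La M$ and that, for $j\le3$ and all $q$ including $0$,
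\begin{equation}\label{pot}
|\p^jW_q|\le c_q(W_0+1),\qquad \sum_qc_q\Big(1+\frac{|q|}M\Big)^4\Big(1+\mathbf 1_{q^2\ne0}\frac{M^2}{|q^2|}\Big)\le\La .
\end{equation}

Move the offsets into the amplitudes of the idlers. Then $(U^{p-1})_0$ is the mean of an even power of a real trigonometric polynomial, so $W_0\ge\zeta M(\sum|U_\xi|^2)^s$. At covered points, Proposition~\ref{prop:main}(iv) gives $W_0\ge\zeta M/\La$. There \eqref{pot} follows from (iii) and Lemma~\ref{lem:res}.

Now consider a point which is not covered. By Lemma~\ref{lem:net}(a),(b), only background beams can exceed $M^{-1/2}$ there, and only in the region where (iv) holds. Let $y=\sum\chi_k+M^{-1/2}$, summed over these beams. Then $|U_{[k]}|\le\La y$ for all beams, and $\zeta My^{2s}\le\La(W_0+1)$. Also $|\p y|\le\La y$. Interpolation with the Gevrey bounds, on balls of radius $1/\La$, gives $|\p^jU_{[k]}|\le\La y$, because $\log M\le\La$. This proves \eqref{pot}. The background beams were introduced for this purpose only.

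\subsection{The energy estimate}

\begin{prop}\label{prop:energy}
If $\Box w+Ww=F$ in stage $n$, then for any two times $t,t'$ of that stage
\[
\|(w,\p w)(t)\|_{L^2}\le e^{\La}\Big(\|(w,\p w)(t')\|_{L^2}+\sup_{\rm stage}\|(F,\p F)\|_{L^2}\Big).
\]
\end{prop}

\begin{proof}
In this proof all norms are in $L^2(\R^3)$, and $\lesssim$ and $O(\cdot)$ allow factors $\La$. The stage has length at most $\La$.

Put $Z=\sum_{q^2\ne0}W_qe^{iq\cdot x}/q^2$. Then $M|Z|+|\p Z|\lesssim1$, and $\Box Z$ cancels the nonresonant part of $W$ up to $O(1)$. After dividing $w$ by $1+Z$ we have
\[
\Box w+(W_0+W_N)w=F_1,
\]
where $W_N$ is the sum over null $q$. The function $F_1$ is a combination of $F,w,\p w$, with coefficients $O(1)$ whose derivatives are $O(M)$.

Let $W_1=W_0+\La_1^2$, where $\La_1$ is large compared with the bound in \eqref{pot}. Let $\Pi$ project onto spatial frequencies below one quarter of the smallest null $|\mathbf q|$, and below $M$. Put $a=\Pi w$, $b=w-a$, and
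\[
E_a=\|\p a\|+\|W_1^{1/2}a\|,\qquad E=E_a+\|\p b\|+\|(F,\p F)\| .
\]
We have $\|b\|\lesssim E/M$ and $\|\p(W_qa)\|\lesssim c_qME$. The functions $(1-\Pi)(W_0a)$ and $\Pi(W_Na)$ involve only frequencies $\gtrsim M$ of $W_0a$ and $W_qa$. Hence
\begin{equation}\label{split}
(\Box+W_1)a=g,\quad \|g\|+M^{-1}\|\p g\|\lesssim E,\qquad \Box b=-W_Na+O(E).
\end{equation}
To bound $\p_t\Pi F_1$ we used the equation for $\p_t^2w$ and moved one spatial derivative onto $\Pi$. Since $|\p_tW_1|\lesssim W_1$, it follows that $|\dot E_a|\lesssim E$.

The source $W_Na$ is large, but it is nearly a derivative along the rays. For a null $q=q^0(1,\om)$ let $L=\p_t+\om\cdot\nabla$ and $\underline L=\p_t-\om\cdot\nabla$, so that $\Box=L\underline L-\Delta_\perp$. Put $R=(W_1-\Delta_\perp)^{-1}$. We test the equation for $R\phi$ with $W_1R\phi$ and use $|\Delta_\perp W_1|\le W_1^2$. This gives $\|W_1R\|\le2$ and $\|\Delta_\perp R\|\le3$. Define $B_q=W_qR\underline La$. By \eqref{split},
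\[
LB_q=-W_qa+h_q,\qquad h_q=W_qRg+(LW_q)R\underline La-W_qR(LW_1)R\underline La .
\]
From \eqref{pot} and $\|\p^2a\|\lesssim ME_a+E$ we get
\[
\|h_q\|+M^{-1}\|\p h_q\|\lesssim c_qE,\qquad \|B_q\|+M^{-1}\|\p B_q\|\lesssim c_q(E_a+E/M).
\]
Also $\Box B_q=\underline L(h_q-W_qa)-\Delta_\perp B_q=O(c_qME)$. Therefore $\Psi=\sum e^{iq\cdot x}B_q/(2iq^0)$ satisfies
\[
\Box\Psi=-W_Na+O(E),\qquad\|\p\Psi\|\lesssim E_a+E/M .
\]
Thus $\Box(b-\Psi)=O(E)$ and $E\lesssim E_a+\|\p(b-\Psi)\|+\|(F,\p F)\|$. Gronwall's inequality finishes the proof, as $M\le e^\La$.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:1} and~\ref{thm:2}}
Return to the original units. On $[t_0,0)\times\R^3$ we solve
\[
\Box w+\zeta\big[(u_a+w)^p-u_a^p\big]=-\zeta\big[\Box u_a+u_a^p\big]
\]
with zero data at $t=0$. Let $\varepsilon_n=\exp(-P_n^{1/2})$. By Proposition~\ref{prop:energy}, a source in stage $n'$ is amplified on its way back to any earlier stage by at most
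\[
\exp\Big(\sum_{j\le n'}\La_j\Big)\le\varepsilon_{n'}^{-o(1)} .
\]
Derivatives of $w$ solve the same linear equation with lower order sources, and these cost only powers of $N_{n'}$. So a source of size $\varepsilon_n^{c}$ in each stage $n$ produces a solution of size $\varepsilon_n^{c-o(1)}$, in any fixed Sobolev norm.

The residual is $O(\varepsilon_n)$. On the set where $\|(w,w_t)\|_{H^3\times H^2}\le\varepsilon_n^{0.9}$ in stage $n$, the nonlinear remainder is $O(\varepsilon_n^{1.7})$. For large $n_0$, the contraction principle gives a solution in this set. Differentiating the equation repeatedly shows that $w$ is smooth. Then $u=u_a+w$ solves \eqref{NLW} in $\cC\cap\{t_0\le t<0\}$ and is smooth up to the boundary.

At the start of stage $n$, a main carrier has amplitude at least $cA$ on a ball of radius $cL_n$ inside $\cC$. Every other mode of $U$ differs from it in spatial frequency by at least $M^{1/2}/L_n$. The correctors and $w$ are $o(A)$. Testing against this mode gives
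\[
\sup_{|\mathbf x|\le|t|}|u|\ge cA\,(N_n/L_n)^{1/(p-1)}\ge D_n^{-2.11/(p-1)}
\]
for large $K$ and $n$, since $KK_1=K^{17/8}$. This proves Theorem~\ref{thm:2}.

Finally, extend the data of $u$ at time $t_0$ to real functions in $C_c^\infty(\R^3)$. By finite propagation speed, the corresponding solution agrees with $u$ in the cone as long as it exists. Its lifespan is therefore at most $|t_0|$. A smooth solution which stays bounded can be continued, so its supremum norm is unbounded at the end of its lifespan. This proves Theorem~\ref{thm:1}. \qed

\end{document}
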